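\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\ttau}{\tilde\tau}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{The Mixing Transition of $\bbZ_2$ Lattice Gauge Theory\\
and of the Four-Dimensional Toric Code}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider heat bath dynamics for Wegner's $\bbZ_2$ gauge theory on the
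three-dimensional torus of side length $L$, and for its analogues in all
dimensions $d\ge3$. We prove that the dynamics becomes exponentially slow
exactly at the thermodynamic transition point. The mixing time is polynomial
in $L$ throughout the confined phase, at most $\exp(C\log^3L)$ at the critical
point, and $e^{\Theta(L)}$ throughout the deconfined phase. The upper bounds
hold for every choice of the signs of the couplings. For $d=4$ it follows that
the toric code is a self-correcting quantum memory if and only if its
temperature is strictly below the critical one.
\end{abstract}

\section{Introduction}

A basic question about a local Markov chain for a lattice model is whether it
slows down at the same temperature at which the model changes phase. For the
Ising model there is a well developed theory of this question, reviewed in
\cite{Mar}, and in two dimensions the critical point is also under control
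\cite{LS}. For the Potts model with many colors, Borgs, Chayes and Tetali
\cite{BCT} showed that the mixing time on the $d$-dimensional torus is
exponential in $L^{d-1}$ at and below the transition temperature. In these
examples the slowdown comes from the coexistence of phases which can be told
apart locally.

Here we study the simplest model with no local order parameter, the $\bbZ_2$
gauge theory of Wegner \cite{Weg}. Its low-temperature states on the torus
differ only in their homology. The same is true of the four-dimensional toric
code, the standard example of a quantum memory which is protected by a cold
environment \cite{DKLP}, and whose thermal dynamics consists of two copies of
a model of this kind. Both systems are expected to retain information for an
exponentially long time below the critical temperature, and to lose it quickly
otherwise; see \cite{HWM} for numerical work on the toric code.

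The known results treat the two ends of the temperature range. Alicki and
M., P.\ and R.\ Horodecki \cite{AHHH} proved that the toric code is stable at
sufficiently low temperature. Stahl, Placke, Khemani and Li \cite{SPKL} proved
an exponential lower bound on the mixing time of the deconfined
three-dimensional gauge theory, which survives perturbations. Malacan
\cite{Mal} proved slow mixing for a general family of $\bbZ_2$ gauge theories
at large $\beta$, and rapid mixing at small $\beta$ under Dobrushin's
condition. There are also general criteria which derive rapid mixing from decay
of correlations \cite{Ste,YK}, and a nonlocal cluster algorithm which samples
the toric code efficiently at all temperatures \cite{HJV}. To our knowledge, it
was not known that the local dynamics is subexponential all the way to the
critical point, nor at that point. We prove both, without using any decay of
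correlations.

Our starting point is the method of \cite{BCT}. There the upper bound is
obtained by cutting the graph along a hierarchical partition, at a price which
is exponential in the number of interactions cut. The lower bound is obtained
by separating the defects which have a well defined interior from those which
are forced to be large by the topology of the torus. The second idea carries
over to our model with little change. The first, applied directly, gives only
$e^{O(L^{d-1})}$. The main work is to show that, when the defects are lines,
one may instead pay a power of a single two-point function of the dual Ising
model.

We now define the model. Let $d\ge3$ and let $T=(\bbZ/L\bbZ)^d$, regarded as a
cubical complex. Each plaquette $p$ carries a spin $\sigma_p=\pm1$, and each
edge $e$ carries a fixed coupling $J_e=\pm1$. The Gibbs measure is
\begin{equation}\label{gibbs}
\pi(\sigma)\ \propto\ \exp\Bigl(\beta\sum_eJ_e\prod_{p\ni e}\sigma_p\Bigr).
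\end{equation}
For $d=3$, passing to the dual lattice puts the spins on links and the
interactions on plaquettes. The case $J\equiv1$ is then Wegner's model, and
random signs give the random-plaquette gauge model of \cite{WHP}. For
$J\equiv1$ and any $d$, the model is dual to the Ising model on $\bbZ^d$ with
coupling $K$, where
\[
x:=e^{-2\beta}=\tanh K .
\]
Its transition point $\beta_c=\beta_c(d)$ is therefore given by
$e^{-2\beta_c}=\tanh K_c(d)$, with $K_c(d)$ the critical Ising coupling. The
confined phase $\beta<\beta_c$ corresponds to $K>K_c$.

In heat bath dynamics, each spin is resampled at rate one from its conditional
distribution. Let $\tau$ be the first time at which the total variation
distance from $\pi$ is at most $1/(2e)$ for every initial state. Throughout the
paper $L$ is sufficiently large, and $c,C$ are positive constants which depend
only on $d$ and $\beta$ and may change from line to line.

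\begin{theorem}\label{thm:upper}
Let $d\ge3$. For every choice of the signs $J_e$,
\begin{align}
\tau&\le L^{C} &&\text{for }\beta<\beta_c,\label{up-poly}\\
\tau&\le \exp(C\log^3L) &&\text{for }\beta=\beta_c,\label{up-crit}\\
\tau&\le e^{CL} &&\text{for }\beta>\beta_c.\label{up-exp}
\end{align}
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $d\ge3$ and $J\equiv1$. Then $\tau\ge e^{cL}$ for every $\beta>\beta_c$.
\end{theorem}

The principal new statements are \eqref{up-poly} and \eqref{up-crit}. The bound
\eqref{up-exp} is in the spirit of Temme's energy barrier bound \cite{Tem}.
Theorem~\ref{thm:lower} is the bottleneck argument of \cite{AHHH,BCT,SPKL,Mal},
combined with the sharpness of the Ising transition. We do not claim that the
first two bounds are optimal; the truth should be logarithmic in
\eqref{up-poly} and polynomial in \eqref{up-crit}.

For the toric code and its Davies generator $\cL$, which are defined in
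Section~\ref{sec:alg}, we obtain the following. Part (b) is the criterion for a
stable qubit used in \cite{AHHH}.

\begin{corollary}\label{cor:toric}
Let $\rho$ be the Gibbs state of the four-dimensional toric code at inverse
temperature $\beta$, and let $\beta_c=\beta_c(4)$.

\noindent{\bf (a)} Let the initial state commute with all checks; for instance,
let it be a code state. Then the evolved state is within trace distance
$e^{-L}$ of $\rho$ after time $L^C$ if $\beta<\beta_c$, after time
$\exp(C\log^3L)$ if $\beta=\beta_c$, and after time $e^{CL}$ if
$\beta>\beta_c$.

\noindent{\bf (b)} If $\beta>\beta_c$, there are anticommuting observables
$\bar X,\bar Z$ with eigenvalues $\pm1$ such that
$\tr(\rho\,O\,e^{t\cL}O)\ge1-te^{-cL}$ for $O\in\{\bar X,\bar Z\}$ and all
$t\ge0$.
\end{corollary}

Informally, the violated interactions form lines of flux, and to change the
homology of the spin configuration one must drag such a line across the torus.
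For $\beta>\beta_c$ the line has positive tension, and this costs $e^{cL}$. For
$\beta<\beta_c$ it can be hidden among the thermal flux lines inside a ribbon
of logarithmic width, at polynomial cost.

Section~\ref{sec:prelim} sets up the Markov chains and outlines the proofs.
Section~\ref{sec:flux} introduces the flux representation and states two
estimates for the Ising model, whose proofs are in the appendix. The upper
bounds away from and at the transition point are proved in
Sections~\ref{sec:upper} and~\ref{sec:crit}, which can be read independently of
each other. Section~\ref{sec:lower} contains the lower bound and the
application to the toric code.

\section{MCMC Preliminaries}\label{sec:prelim}

\subsection{The Gauge Theory and Toric Code Dynamics}\label{sec:alg}

Let $C_i$ be the group of $i$-chains of $T$ with coefficients in $\bbZ_2$. Thus
a chain is a set of $i$-cells, and $+$ is symmetric difference. We write
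$\partial$ for the boundary map and $|\cdot|$ for cardinality. We identify
$\sigma$ with the chain $a=\{p:\sigma_p=-1\}\in C_2$, and we let
$j=\{e:J_e=-1\}$. The \emph{flux} of $a$ is the set of violated interactions,
\[
\eta(a)=\partial a+j,\qquad\text{so that}\qquad \pi(a)=x^{|\eta(a)|}/Z .
\]
A step of the heat bath chain replaces $a$ by $a+p$ for a plaquette $p$.

The toric code has a qubit on each plaquette of the four-dimensional torus. Its
\emph{checks} are the commuting operators $A_e=\prod_{p\ni e}X_p$, one for each
edge, and $B_q=\prod_{p\in\partial q}Z_p$, one for each $3$-cell. Its
Hamiltonian is $-\sum A_e-\sum B_q$. For a single-qubit operator
$P\in\{X_p,Z_p\}$, let $P(\omega)$ be the part of $P$ which raises the energy
by $\omega$. The Davies generator with heat bath rates acts on observables by
\[
\cL O=\sum_{P,\omega}\frac1{1+e^{\beta\omega}}
\Bigl(P(\omega)^*OP(\omega)-\tfrac12\{P(\omega)^*P(\omega),O\}\Bigr).
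\]
The Gibbs state $\rho$ is stationary for this evolution.

\subsection{Conditional Variances and the Mixing Time}

For a subgroup $U\subset C_2$, let $E_Uf(a)$ be the $\pi$-average of $f$ over
the coset $a+U$, and let
\[
\cV_U(f)=\bE_\pi\bigl(f-E_Uf\bigr)^2 .
\]
If $N$ is a set of plaquettes, $E_N$ and $\cV_N$ refer to the subgroup
generated by $N$. We write $\la b\ra=\{0,b\}$. The Dirichlet form and the
inverse gap of the heat bath chain are
\[
\cE(f)=\sum_p\cV_{\la p\ra}(f),\qquad
\ttau=\sup_f\frac{\var_\pi f}{\cE(f)} .
\]
Since $\min\pi\ge e^{-CL^d}$, the usual comparison \cite{LP} gives
\begin{equation}\label{gap-mix}
\ttau\le\tau\le CL^d\,\ttau .
\end{equation}
The probabilities $\pi(a+p)$ and $\pi(a)$ agree up to a bounded factor, so
\begin{equation}\label{flip}
c\,\cE(f)\le\sum_p\bE_\pi\bigl(f(a+p)-f(a)\bigr)^2\le C\,\cE(f).
\end{equation}

We use two properties of $\cV$. First, if $U\subset U'$, then
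\begin{equation}\label{tower}
\cV_{U'}(f)=\cV_U(f)+\cV_{U'}(E_Uf).
\end{equation}
Second, suppose that no edge lies in the boundaries of elements of two
different subgroups among $U_1,\dots,U_k$. Then
\begin{equation}\label{product}
\cV_{U_1+\dots+U_k}(f)\le\sum_i\cV_{U_i}(f).
\end{equation}
Indeed, the weight of $a+u_1+\dots+u_k$ factorizes over $i$. The conditional
measure on $a+U_1+\dots+U_k$ is therefore the image of a product measure on
$U_1\times\dots\times U_k$, and \eqref{product} is the Efron--Stein inequality.

\subsection{Proof Strategy}

The fluxes of two configurations differ by a union of loops. Jerrum and
Sinclair \cite{JS} observed that these loops can be unwound one edge at a time
with only polynomial congestion. This is also why the worm algorithm is fast
\cite{CGHT}. The intermediate states have two loose ends, however, and so they
are not available to our chain.

In Section~\ref{sec:upper} we join the loose ends by a chord made of a few
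straight segments, and we average over the spins in a ribbon around the chord.
By Griffiths' inequality, the chord then costs only the inverse of an Ising
correlation in the ribbon, whatever happens outside. The averaging is paid for
by a cutting argument, which is exponential in the cross section of the ribbon.
For $K>K_c$, a cross section of order $\log L$ makes both costs polynomial.

At $K_c$, thin ribbons have poor correlations. In Section~\ref{sec:crit} we
therefore use a hierarchical partition, as in \cite{BCT}, and absorb the loose
ends in the pieces of the partition. Each of the $O(\log L)$ levels costs
$\exp(C\log^2L)$.

\section{Flux Representation}\label{sec:flux}

A \emph{box} in $T$ is a product of $d$ cyclic intervals, each with at most
$L-1$ vertices. A cell belongs to a box $B$ if all its vertices do. We write
$E(B)$ for the edges of $B$ and $C_2(B)$ for its $2$-chains, and abbreviate
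$\cV_{C_2(B)}$ to $\cV_B$. A box is contractible. Hence every $1$-cycle in $B$
bounds a $2$-chain in $B$, and every $2$-cycle in $B$ bounds a $3$-chain in
$B$. On the torus, the group $\cK$ of $2$-cycles is generated by the boundaries
of the $3$-cells together with the $\binom d2$ coordinate $2$-tori through the
origin.

For a set $S$ of vertices of $B$, let
\[
Z_B(S)=\sum_{\zeta\subset E(B):\ \partial\zeta=S}x^{|\zeta|}.
\]
By the high-temperature expansion, $Z_B(S)/Z_B(\emptyset)$ is the expectation
$\la\prod_{v\in S}s_v\ra_B$ in the Ising model on $B$ with coupling $K$ and
free boundary conditions. Griffiths' second inequality \cite{FV} then gives,
for every $S$ and all $u,v\in B$,
\begin{equation}\label{griffiths}
\la s_us_v\ra_B\,Z_B(S)\ \le\ Z_B(S+u+v)\ \le\ \la s_us_v\ra_B^{-1}Z_B(S).
\end{equation}

\begin{lemma}\label{lem:hide}
Let $y$ be a path from $u$ to $v$ in a box $B$, and let $U\supset C_2(B)$ be a
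subgroup of $C_2$. Then for every $\zeta\in C_1$,
\[
\sum_{b\in U}x^{|\zeta+y+\partial b|}
\le\la s_us_v\ra_B^{-1}\sum_{b\in U}x^{|\zeta+\partial b|}.
\]
\end{lemma}

\begin{proof}
After splitting $U$ into cosets of $C_2(B)$, we may assume that $U=C_2(B)$.
Then $\partial b$ takes each $1$-cycle of $B$ as a value equally often. With
$S=\partial(\zeta\cap E(B))$, the two sums are the same multiple of
$Z_B(S+u+v)$ and of $Z_B(S)$, respectively. Now apply \eqref{griffiths}.
\end{proof}

A \emph{line} is an axis-parallel loop of length $L$ in $T$. A \emph{segment}
is a path of at most $L/2$ edges contained in a line. The next two lemmas are
proved in the appendix.

\begin{lemma}\label{lem:ribbon}
Let $K>K_c$. Every segment lies in a box $B$ whose vertices are covered by at
most $C\log L$ lines, and in which the endpoints $u,v$ of the segment satisfy
$\la s_us_v\ra_B\ge L^{-C}$.
\end{lemma}

\begin{lemma}\label{lem:critical}
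Let $K=K_c$ and $n\ge1$. If each side of a box $B$ has $n$ or $n+1$ vertices,
then $\la s_us_v\ra_B\ge\exp(-C\log^2(2n))$ for all $u,v\in B$.
\end{lemma}

\section{Upper Bounds Away from the Transition Point}\label{sec:upper}

We prove a general bound which balances the width of a ribbon against the
correlations inside it.

\begin{theorem}\label{thm:ribbon}
Suppose that every segment $y$ lies in a box $B(y)$ whose vertices are covered
by $w$ lines, and in which the endpoints $u,v$ of $y$ satisfy
$\la s_us_v\ra_{B(y)}\ge G$. Then $\ttau\le(Le^w/G)^C$.
\end{theorem}

\begin{proof}[Proof of \eqref{up-poly} and \eqref{up-exp}]
If $\beta<\beta_c$, Lemma~\ref{lem:ribbon} allows us to take $w=C\log L$ and
$G=L^{-C}$. For any $\beta$ we may take $B(y)$ to be the segment itself, with
$w=1$ and $G=x^{L/2}$. Both bounds now follow from \eqref{gap-mix}.
\end{proof}

The rest of this section proves Theorem~\ref{thm:ribbon}. We fix a function
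$f$ on $C_2$.

\subsection{Thin Sets}

The first lemma is the cutting bound. We use a linear order, as in the cutwidth
bound of \cite{BKMP}, because repeated bisection of a long ribbon would lose a
logarithm in the exponent.

\begin{lemma}\label{lem:thin}
Let $N$ be a set of plaquettes, each of which has a vertex on one of $w\ge1$
given lines. Then $\cV_N(f)\le L^Ce^{Cw}\cE(f)$.
\end{lemma}

\begin{proof}
Assign such a vertex $v$ to each $p\in N$, and order $N$ by the height
$\sum_i\dist(v_i,0)$, where distance is measured in $\bbZ/L\bbZ$. A line has at
most two vertices of any given height, and plaquettes which share an edge have
heights differing by at most $4$. Hence, for each $t$, at most $Cw$ edges
belong both to one of the first $t$ plaquettes of $N$ and to one of the others.

Let $a\sim\pi$, and obtain $a'$ by resampling $a$ on $N$. Exchanging the first
$t$ spins of $N$ between $a$ and $a'$ is a bijection on pairs. It changes the
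weight of the pair only through the edges just counted. So the configuration
$a^t$ which this exchange produces from $a$ has density at most $e^{Cw}$ with
respect to $\pi$. Therefore
\[
2\cV_N(f)=\bE\bigl(f(a)-f(a')\bigr)^2
\le|N|\sum_t\bE\bigl(f(a^t)-f(a^{t-1})\bigr)^2\le L^Ce^{Cw}\cE(f),
\]
where the last step uses \eqref{flip}.
\end{proof}

\subsection{Chords}

A \emph{rectangle} is the set of plaquettes in a product of two segments with
different directions. It is a \emph{strip} if one of the two segments is a
single edge.

\begin{lemma}\label{lem:chord}
There are a constant $m_0=m_0(d)$ and linear maps $Y:C_1\to C_1$ and
$D:C_1\to C_2$ such that $F+Y(F)=\partial D(F)$ for all $F\in C_1$, and

\noindent(i) $D(e)$ is a sum of at most $m_0$ rectangles for each edge $e$;

\noindent(ii) $Y(F)$ is a sum of fewer than $m_0$ segments if
$|\partial F|\le2$;

\noindent(iii) $Y(F)=0$ if $F\in\partial C_2$.
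\end{lemma}

\begin{proof}
Represent the vertices by $\{0,\dots,L-1\}^d$. Let $h(v)$ be the path from $0$
to $v$ which raises the coordinates to their values in the order $1,\dots,d$.
Let $\lambda_i$ be the line through $0$ in direction $i$. Let $\epsilon_i(F)$
be the parity of the number of edges of $F$ on which the $i$th coordinate
passes from $L-1$ to $0$. Put
\[
Y(F)=\sum_{v\in\partial F}h(v)+\sum_i\epsilon_i(F)\lambda_i .
\]
This map is linear and satisfies (ii). It vanishes on the boundary of each
plaquette, which gives (iii).

Now let $e=uv$ be an edge in direction $i$. Obtain $e'=u'v'$ from $e$ by
setting the coordinates $i+1,\dots,d$ to zero. The part of $h(u)$ beyond $u'$
is parallel to the part of $h(v)$ beyond $v'$. Together with $e$ and $e'$,
these two paths bound a sum of at most $3d$ strips. If $\epsilon_i(e)=0$, then
$e'+h(u')+h(v')=0$. Otherwise $e'+h(u')+h(v')$ is the line in direction $i$
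through $z=(u_1,\dots,u_{i-1},0,\dots,0)$. This line and $\lambda_i$ together
bound the cylinder over $h(z)$, which is a sum of at most $9d$ rectangles. In
both cases $e+Y(e)$ is the boundary of a chain $D(e)$ as in (i). Extend $D$ by
linearity.
\end{proof}

We take $m_0\ge9$ and put $m=5m_0$. Call $y\in C_1$ a \emph{chord} if it is a
sum of at most $m$ segments. Fix one such representation $y=\sum y_i$ for each
chord, the empty one for $y=0$. Let $N(y)$ be the set of plaquettes in the
boxes $B(y_i)$. A \emph{state} is a pair $(a,y)$ with $y$ a chord. We give it
the weight and the value
\[
W(a,y)=x^{|\eta(a)+y|}/Z,\qquad \hat f(a,y)=E_{N(y)}f(a).
\]
In particular, $W(a,0)=\pi(a)$ and $\hat f(a,0)=f(a)$. Applying
Lemma~\ref{lem:hide} to the segments of $y$ one after another, we find that
\begin{equation}\label{coset}
\sum_{a\in\mathcal A}W(a,y)\le G^{-m}\pi(\mathcal A)
\end{equation}
whenever $\mathcal A$ is a union of cosets of the group generated by $N(y)$.

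A \emph{move} is a triple $(y,\theta,y')$ in which $y$ and $y'$ are chords,
$\theta$ is a strip or $0$, and $|y+y'+\partial\theta|\le1$. It takes the state
$(a,y)$ to $(a+\theta,y')$. There are at most $L^C$ moves.

\begin{lemma}\label{lem:move}
For every move,
\[
\sum_aW(a,y)\bigl(\hat f(a,y)-\hat f(a+\theta,y')\bigr)^2
\le(Le^w/G)^C\,\cE(f).
\]
\end{lemma}

\begin{proof}
Let $N=N(y)\cup N(y')\cup\theta$ and $g=E_Nf$. The function
$\hat f(\cdot,y)-g$ does not depend on the spins in $N(y)$. So \eqref{coset}
and \eqref{tower} give
\[
\sum_aW(a,y)\bigl(\hat f(a,y)-g(a)\bigr)^2
\le G^{-m}\,\bE_\pi\bigl(E_{N(y)}f-E_Nf\bigr)^2\le G^{-m}\cV_N(f).
\]
The same holds for $y'$. Moreover, $g(a+\theta)=g(a)$ and
$W(a,y)\le x^{-1}W(a+\theta,y')$. The sum in the lemma is therefore at most
$4x^{-1}G^{-m}\cV_N(f)$. Finally, Lemma~\ref{lem:thin} applies to $N$ with
$2mw+1$ lines.
\end{proof}

Suppose that $y$ is a sum of at most $m_0$ segments and $b$ is a sum of at most
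$m_0$ rectangles. Adding these rectangles strip by strip takes $(a,y)$ to
$(a+b,y+\partial b)$ in at most $m_0L$ moves. We call this a \emph{sweep} of
$b$. Each partial sum consists of at most $m_0$ rectangles, so the second
coordinate remains a chord. The chain $\eta(a)+y$ is constant during a sweep.

\subsection{Proof of Theorem~\ref{thm:ribbon}}

Let $a,a'$ be independent samples from $\pi$, and let
$F=\partial(a+a')=\eta(a)+\eta(a')$. Put $a''=a+D(F)$. By
Lemma~\ref{lem:chord}(iii), $\partial a''=\partial a'$. Given $\partial a$ and
$\partial a'$, the configurations $a$ and $a'$ are independent and uniform on
their cosets of $\cK$. Hence $a''$ and $a'$ are conditionally independent and
uniform on a common coset, and
\begin{equation}\label{split}
\var_\pi f=\tfrac12\bE\bigl(f(a)-f(a')\bigr)^2
\le\bE\bigl(f(a)-f(a'')\bigr)^2+2\cV_{\cK}(f).
\end{equation}

We first bound the last term. By \eqref{product},
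$\cV_\cK(f)\le\frac14\sum_z\bE_\pi(f(a+z)-f(a))^2$, where $z$ runs over the
boundaries of $3$-cells and the coordinate tori. Each $z$ is a sum of at most
$9$ rectangles, and its sweep leads from $(a,0)$ to $(a+z,0)$. The intermediate
states have the form $(a+b,\partial b)$ with $b$ independent of $a$, and
$W(a+b,\partial b)=\pi(a)$. By the Cauchy--Schwarz inequality and
Lemma~\ref{lem:move}, $\cV_\cK(f)\le(Le^w/G)^C\cE(f)$.

For the other term we use the unwinding of \cite{JS}. For each even subgraph
$F$, fix an order $e_1,e_2,\dots$ of its edges which runs through Euler tours
of its components. Then $F_t=e_1+\dots+e_t$ satisfies $|\partial F_t|\le2$. We
join $(a,0)$ to $(a'',0)$ through the states
\[
\bigl(a+D(F_t),\,Y(F_t)\bigr),\qquad t=0,\dots,|F|.
\]
To pass from $t-1$ to $t$, first add $e_t$ to the chord, and then sweep
$D(e_t)$. Lemma~\ref{lem:chord} shows that these are legitimate moves and that
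they end in the right state.

Index the states on this path by pairs $(t,i)$, where $t$ is the number of
edges added so far and $i$ is the number of strips added in the current sweep.
There are at most $L^C$ indices. The state with index $(t,i)$ has the form
$(a+b,y)$, where $b$ and $y$ depend only on $F,t,i$, and where
$\partial b+y=F_t$. For a fixed index, consider the map
\[
(a,a')\longmapsto(\alpha,\alpha')=(a+b,\,a'+b).
\]
It is injective, because $\alpha+\alpha'$ determines $F$ and hence $b$. We have
$\eta(\alpha)+y=\eta(a)+F_t$ and $\eta(\alpha')+y=\eta(a')+F_t$. Each edge of
$F_t$ lies in exactly one of $\eta(a)$ and $\eta(a')$, so
\[
\pi(a)\pi(a')=W(\alpha,y)\,W(\alpha',y).
\]
We sum over $\alpha'$ and use \eqref{coset} with $\mathcal A=C_2$. This shows
that the state with a given index equals $(\alpha,y)$ with probability at most
$G^{-m}W(\alpha,y)$. Applying the Cauchy--Schwarz inequality along the path, we
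get
\[
\bE\bigl(f(a)-f(a'')\bigr)^2\le L^CG^{-m}\sum_{(y,\theta,y')}\sum_\alpha
W(\alpha,y)\bigl(\hat f(\alpha,y)-\hat f(\alpha+\theta,y')\bigr)^2 .
\]
Together with Lemma~\ref{lem:move} and \eqref{split}, this proves the theorem.
\qed

\section{Upper Bound at the Transition Point}\label{sec:crit}

Let $R$ be either a box or the whole torus. Divide each side of $R$ into four
intervals, each with $n$ or $n+1$ vertices. The $4^d$ products of these
intervals are called \emph{tiles}. A \emph{block} is a box formed by two
consecutive intervals in each direction, cyclically consecutive if $R=T$. Every
plaquette and every $3$-cell of $R$ lies in a block.

\begin{lemma}\label{lem:subdivide}
Suppose that $\la s_us_v\ra_Q\ge G$ for every tile $Q$ and all $u,v\in Q$. Then
\[
\cV_R(f)\le(2n/G)^C\sum_B\cV_B(f),
\]
where the sum is over the blocks of $R$.
\end{lemma}

Once such a bound is available, it can be iterated as in \cite{BCT,LS,Mar}.

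\begin{proof}[Proof of \eqref{up-crit}]
For $k\ge2$ with $2^k\le L$, divide $\bbZ/L\bbZ$ into the intervals
$[\lfloor iL/2^k\rfloor,\lfloor(i+1)L/2^k\rfloor)$. These partitions are
nested, and at level $k$ each interval has $\lfloor L/2^k\rfloor$ or
$\lfloor L/2^k\rfloor+1$ vertices. The torus consists of $4^d$ tiles of level
$2$, and a block of level $k$ consists of $4^d$ tiles of level $k+1$.

Apply Lemma~\ref{lem:subdivide} to $T$, then to each of its blocks, and so on.
By Lemma~\ref{lem:critical}, each level costs a factor of at most
$\exp(C\log^2L)$, including the number of blocks. There are at most $\log_2L$
levels. The blocks of the last level have bounded size, so they satisfy
$\cV_B(f)\le C\cE(f)$ by Lemma~\ref{lem:thin}'s argument applied to a bounded
set. Thus $\ttau\le\exp(C\log^3L)$, and \eqref{gap-mix} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:subdivide}]
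Write $\Theta$ for any factor bounded by $(2n/G)^C$.

\smallskip\noindent\emph{Step 1: Averaging inside the tiles.}
Let $U$ be the group generated by the plaquettes which lie in a single tile and
by the boundaries of the $3$-cells of $R$. For a block $B$, the group
$U+C_2(B)$ is the sum of $C_2(B)$, the groups $C_2(Q)$ for the tiles $Q$
outside $B$, and the groups $\la\partial q\ra$ for the $3$-cells $q$ of $R$.
These satisfy the hypothesis of \eqref{product}, and each is contained in the
group of some block. Hence
\begin{equation}\label{step1}
\cV_U(f)\le\cV_{U+C_2(B)}(f)\le\Theta\sum_{B'}\cV_{B'}(f).
\end{equation}
Let $g=E_Uf$. We will find a family $\mathcal B$ of at most $Cn^d$ chains, each
supported in a block, such that
\begin{equation}\label{goal}
\cV_R(g)\le\Theta\sum_{b\in\mathcal B}\cV_{U+\la b\ra}(g).
\end{equation}
This suffices. Indeed, \eqref{tower} gives $\cV_R(f)=\cV_U(f)+\cV_R(g)$, as
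well as $\cV_{U+\la b\ra}(g)\le\cV_{U+C_2(B)}(f)$ for $b\in C_2(B)$. The lemma
then follows from \eqref{step1}.

\smallskip\noindent\emph{Step 2: Coordinates on $C_2(R)/U$.}
Let $E_0$ be the set of edges of $R$ which join different tiles. For each pair
of adjacent tiles, choose one edge joining them and call it \emph{spare}. Let
$E_1$ be the set of edges in $E_0$ which are not spare. If $e\in E_1$ joins $Q$
and $Q'$, the box $Q\cup Q'$ contains a cycle which meets $E_0$ exactly in $e$
and the spare edge. Choose $b_e\in C_2(Q\cup Q')$ with this cycle as its
boundary.

Let $U'=\{b\in C_2(R):\partial b\cap E_1=\emptyset\}$. This group contains $U$,
and $C_2(R)$ is the direct sum of $U'$ and the groups $\la b_e\ra$. Projecting
the plaquettes of $R$ onto $U'$, we see that $U'$ is generated by the chains
\[
p+\sum_{e\in\partial p\cap E_1}b_e .
\]
Such a chain is supported in any block that contains $p$.

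The group $U'/U$ has bounded order. To see this, let $b\in U'$ and suppose that
$\partial b$ contains no spare edge. Then $\partial b$ is a sum of cycles lying
in single tiles, so $b$ differs from an element of $U$ by a $2$-cycle of $R$.
There are boundedly many spare edges, and at most $2^{\binom d2}$ classes of
$2$-cycles modulo $U$.

We may therefore choose a basis $b_1',\dots,b_r'$ of $U'/U$, with $r\le C$,
among the above generators. Let $\mathcal B$ consist of the $b_e$ and the
$b_i'$. Fix a coset of $C_2(R)$. The cosets of $U$ inside it can be labeled by
pairs $(\omega,\alpha)$, where $\omega=\eta(a)\cap E_1$ is an arbitrary subset
of $E_1$ and $\alpha\in\{0,1\}^r$. Adding $b_e$ changes only $\omega_e$, and
adding $b_i'$ changes only $\alpha_i$.

\smallskip\noindent\emph{Step 3: Comparison with an even subgraph model.}
Write $\eta=\eta(a)$. The conditional probability $\mu(\omega,\alpha)$ of the
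coset $a+U$ is proportional to
\begin{equation}\label{true}
x^{|\eta\cap E_0|}\prod_QZ_Q\Bigl(\bigl(A+\partial(\eta\cap E_0)\bigr)\cap Q\Bigr).
\end{equation}
Here $A=\partial j+\partial(\eta\setminus E(R))$ is the same for all $a$ in our
coset of $C_2(R)$, and each $Z_Q$ is evaluated at a set of even size.

Choose a vertex $o_Q$ in each tile, and let $O$ be the set of these vertices.
For a set $I$ of at most two vertices of $R$, let $\cS_I$ be the set of all
$\zeta\subset E(R)$ which contain no spare edge and for which $\partial\zeta$
agrees with $A+I$ on $R\setminus O$. Put
\[
\nu_I(\omega)=\sum_{\zeta\in\cS_I:\ \zeta\cap E_1=\omega}x^{|\zeta|}
=x^{|\omega|}\prod_QZ_Q(S_Q).
\]
In the last expression, $S_Q$ is the set $(A+I+\partial\omega)\cap Q$, changed
at $o_Q$ if necessary so as to have even size. Let $\nu$ be the probability
measure proportional to $\nu_\emptyset$.

Changing an even set by a bounded even number of vertices changes $Z_Q$ by a
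factor of at most $G^{-C}$, by \eqref{griffiths}. The numbers of tiles and of
spare edges are bounded. Comparing the last display with \eqref{true}, we
obtain
\begin{equation}\label{compare}
\Theta^{-1}\le\frac{\mu(\omega,\alpha)}{2^{-r}\nu(\omega)}\le\Theta,\qquad
\nu_I(\omega)\le\Theta\,\nu_\emptyset(\omega),\qquad
\nu(\omega+e)\le\Theta\,\nu(\omega).
\end{equation}

\smallskip\noindent\emph{Step 4: Unwinding.}
Let $\zeta,\zeta'$ be independent samples from $\cS_\emptyset$ with weights
$x^{|\zeta|}$, so that their restrictions to $E_1$ have law $\nu$. If the
vertices of $O$ are identified, $F=\zeta+\zeta'$ becomes an even subgraph.
Order its edges along Euler tours, by a fixed rule. The set $F_t$ of the first
$t$ edges has at most two odd vertices outside $O$; call this set of vertices
$I$.

For fixed $t$, the map $(\zeta,\zeta')\mapsto(\zeta+F_t,\zeta'+F_t)$ is
injective and preserves the weight, and both components of the image lie in
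$\cS_I$. By \eqref{compare}, the probability that $(\zeta+F_t)\cap E_1=\omega$
is therefore at most
\[
\sum_I\frac{\nu_I(\omega)\sum_{\omega'}\nu_I(\omega')}
{\bigl(\sum_{\omega'}\nu_\emptyset(\omega')\bigr)^2}\le\Theta\,\nu(\omega).
\]
Each of the at most $Cn^d$ steps changes the restriction to $E_1$ in at most
one edge. The Cauchy--Schwarz inequality now shows that, for every function
$\varphi$,
\[
\var_\nu\varphi\le\Theta\sum_{e\in E_1}
\bE_\nu\bigl(\varphi(\omega+e)-\varphi(\omega)\bigr)^2 .
\]
Take the product with the uniform measure on $\alpha$, and pass to $\mu$ by the
first bound in \eqref{compare}. This gives
\[
\var_\mu g\le\Theta\sum_{b\in\mathcal B}\bE_\mu\bigl(g(a+b)-g(a)\bigr)^2 .
\]
By \eqref{compare}, the cosets $a+U$ and $a+b+U$ have the same probability up
to a factor $\Theta$. Each squared difference is thus at most $\Theta$ times
the conditional variance of $g$ on the union of these two cosets. Averaging
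over the cosets of $C_2(R)$ gives \eqref{goal}.
\end{proof}

\section{Lower Bound on the Mixing Time}\label{sec:lower}

In this section $J\equiv1$, so that $\eta(a)=\partial a$.

\subsection{The Probability of a Long Flux Line}

Call $a$ \emph{good} if every connected component of $\partial a$ has
$\ell_\infty$-diameter at most $L/10$, and \emph{bad} otherwise.

\begin{lemma}\label{lem:bad}
If $\beta>\beta_c$, then $\pi(a\text{ is bad})\le e^{-cL}$.
\end{lemma}

\begin{proof}
Consider the measure proportional to $x^{|\eta|}$ on all $1$-cycles of $T$. It
can be sampled by drawing a random-cluster configuration for the Ising model on
$T$ with coupling $K$, and then a uniform even subgraph of that configuration
\cite{GJ}. Given the first step, the homology class of $\eta$ is uniform on a
subgroup of $\bbZ_2^d$. So the class is zero with probability at least
$2^{-d}$. Conditioned on this event, $\eta$ has the law of $\partial a$ under
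$\pi$. Consequently, two vertices $u,v$ lie in the same component of
$\partial a$ with probability at most $2^d\la s_us_v\ra_T$.

Let $\Lambda_r=[-r,r]^d$, and let $\partial\Lambda_r$ be its outermost layer of
vertices. Since $K<K_c$, correlations on $\bbZ^d$ decay exponentially
\cite{ABF}. Hence $\sum_{z\in\partial\Lambda_r}\la s_0s_z\ra_{\Lambda_r}\le1/2$
for some fixed $r$. On $\bbZ^d$, and on $T$ for large $L$, the Simon--Lieb
inequality \cite{Sim,Lie} states that
\begin{equation}\label{simon}
\la s_0s_v\ra\le\sum_{z\in\partial\Lambda_r}
\la s_0s_z\ra_{\Lambda_r}\la s_zs_v\ra\qquad(v\notin\Lambda_r).
\end{equation}
Iterating it gives $\la s_us_v\ra_T\le Ce^{-c\dist(u,v)}$. A union bound over
$u$ and $v$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

For each connected cycle of diameter at most $L/10$, fix one of its vertices,
and fix a $2$-chain which it bounds inside the cube of radius $L/10$ around
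that vertex. For good $a$, let $\phi(\partial a)$ be the sum of these chains
over the components of $\partial a$. For bad $a$, let $\phi(\partial a)$ be any
chain with boundary $\partial a$, depending only on $\partial a$. Then
$a+\phi(\partial a)\in\cK$. Let $\psi:C_2\to\bbZ_2$ be a linear map which
vanishes on $\partial C_3$ but not on $\cK$, and put
\begin{equation}\label{chi}
\chi(a)=(-1)^{\psi(a+\phi(\partial a))}.
\end{equation}
Adding a cycle $z$ with $\psi(z)=1$ preserves $\pi$ and reverses the sign of
$\chi$. Hence $\var_\pi\chi=1$.

Suppose that $a$ and $a+p$ are both good. The flux components which contain no
vertex of $p$ are the same in the two configurations. The other components, and
the chains chosen for them, lie within distance $L/5+1$ of a vertex of $p$.
Thus $p+\phi(\partial a)+\phi(\partial(a+p))$ is a $2$-cycle in a box. It
therefore lies in $\partial C_3$, and $\chi(a+p)=\chi(a)$. By \eqref{flip} and
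Lemma~\ref{lem:bad},
\begin{equation}\label{chi-bound}
\cE(\chi)\le CL^d\,\pi(a\text{ is bad})\le e^{-cL}.
\end{equation}
The theorem follows from \eqref{gap-mix}. \qed

\subsection{Proof of Corollary~\ref{cor:toric}}

We use the standard decoupling of the two sectors; compare \cite{AHHH}. Label
the joint eigenvectors of the $X_p$ by $a\in C_2$. Then
$A_e=-1$ exactly when $e\in\partial a$, while $Z_p$ adds $p$ to $a$ and $B_q$
adds $\partial q$. Let $\mathcal A_X$ be the algebra of functions of $a$ which
are invariant under $\partial C_3$. Define $\mathcal A_Z$ in the same way on
the dual torus, where plaquettes remain plaquettes and the two kinds of checks
are exchanged.

The operator $Z_p(\omega)$ is $Z_p$ times a function of the checks $A_e$. So it
commutes with $\mathcal A_Z$, and the corresponding terms of $\cL$ act on
$\mathcal A_X$ as the heat bath generator of \eqref{gibbs}. The same holds with
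$X$ and $Z$ exchanged. If $P_t$ denotes the heat bath semigroup, it follows
that
\begin{equation}\label{decouple}
e^{t\cL}(fg)=(P_tf)(P_tg)\qquad(f\in\mathcal A_X,\ g\in\mathcal A_Z).
\end{equation}
Letting $t\to\infty$ shows that $\tr(\rho f)=\bE_\pi f$, and likewise for $g$.

(a) Conjugation by a check commutes with $\cL$, so the state $\rho_t$ at time
$t$ commutes with all checks. The Pauli expansion of $\rho_t-\rho$ therefore
contains only operators $fg$ in which $f\in\mathcal A_X$ and $g\in\mathcal A_Z$
take the values $\pm1$. For such functions,
$\|P_tf-\bE_\pi f\|_\infty\le(\min\pi)^{-1/2}e^{-t/\ttau}$, and likewise for
$g$. By \eqref{decouple},
$|\tr((\rho_t-\rho)fg)|\le e^{CL^4-t/\ttau}$. There are at most $e^{CL^4}$
Pauli operators, so $\|\rho_t-\rho\|_1\le e^{CL^4-t/\ttau}$. Now apply
Theorem~\ref{thm:upper} and \eqref{gap-mix}.

(b) The function $\chi$ in \eqref{chi} belongs to $\mathcal A_X$. It is the
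logical operator $(-1)^{\psi(a)}$ multiplied by a function of the checks. Call
it $\bar X$. Construct $\bar Z$ in the same way on the dual torus, from a
logical operator which anticommutes with $(-1)^{\psi(a)}$. Then $\bar X$ and
$\bar Z$ anticommute. By \eqref{decouple} and the spectral theorem,
\[
\tr(\rho\bar Xe^{t\cL}\bar X)=\bE_\pi(\chi P_t\chi)\ge1-t\,\cE(\chi),
\]
and similarly for $\bar Z$. The claim follows from \eqref{chi-bound}. \qed

\appendix

\section{Technical Estimates for Ising Correlations}

\subsection{Proof of Lemma~\ref{lem:ribbon}}

We use the random-cluster representation, in which $\la s_us_v\ra_B$ is the
probability that $u$ and $v$ are connected in $B$. Call a translate of
$\Lambda_k$ \emph{regular} if the configuration inside it has an open cluster
which touches all $2d$ faces and contains every open path in it of
$\ell_\infty$-diameter at least $k$. We need the following result, which is
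Pisztora's coarse graining \cite{Pis} combined with Bodineau's slab theorem
\cite{Bod}; see also \cite{DGR}.

\begin{quote}
For $d\ge3$, $K>K_c$ and $\epsilon>0$ there is a $k$ such that, under the
random-cluster measure on $\Lambda_{2k}$ with any boundary condition,
$\Lambda_k$ is regular with probability at least $1-\epsilon$.
\end{quote}

Fix $k$ for $\epsilon=(8e^2)^{-25}$. By symmetry, we may assume that the
segment runs from $0$ to $r\mathbf e_1$, with $r\le L/2$. Let
$\ell=\lceil\log L\rceil$ and $r'=\lceil r/k\rceil$, and put
\[
B=[-3k,r+3k]\times[-2k,(\ell+2)k]\times[-2k,2k]^{d-2}.
\]
This box is covered by $C\log L$ lines in the first direction. Call
$z\in\{0,\dots,r'\}\times\{0,\dots,\ell\}\times\{0\}^{d-2}$ regular if
$kz+\Lambda_k$ is. Among any $\ell$ such sites there are at least $\ell/25$ for
which the cubes $kz+\Lambda_{2k}\subset B$ are disjoint. By the domain Markov
property, all $\ell$ sites are irregular with probability at most
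$\epsilon^{\ell/25}$.

Suppose that no nearest-neighbor path of regular sites joins $\{z_1=0\}$ to
$\{z_1=r'\}$. By planar duality, a path of irregular sites, with diagonal steps
allowed, then joins $\{z_2=0\}$ to $\{z_2=\ell\}$. This has probability at most
$(r'+1)8^\ell\epsilon^{\ell/25}\le1/2$.

The crossing clusters of two neighboring regular cubes are connected, since
each contains a path of diameter $k$ in the overlap. So, with probability at
least $1/2$, an open path in $B$ joins
\[
B_0=B\cap\{|v_1|\le k\}\qquad\text{to}\qquad B_1=B\cap\{|v_1-kr'|\le k\}.
\]
The boxes $B_0$ and $B_1$ contain $0$ and $r\mathbf e_1$, respectively, and
each has at most $C\log L$ edges. All these edges are open with probability at
least $L^{-C}$. The FKG inequality completes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:critical}}

At $K_c$ we have $\sum_{z\in\partial\Lambda_r}\la s_0s_z\ra_{\Lambda_r}\ge1$
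for every $r\ge1$. Otherwise the sum would be smaller than $1$ for some
$K>K_c$ as well, and \eqref{simon} would give exponential decay at that $K$. By
symmetry, each face of $\Lambda_r$ therefore contains a vertex $z$ with
$\la s_0s_z\ra_{\Lambda_r}\ge cr^{1-d}$. We reflect in this face, as in the
analogous percolation bound in \cite{Cer}, and apply Griffiths' inequalities.
This gives
\begin{equation}\label{hop}
\la s_us_{u+2r\mathbf e_i}\ra_B\ge cr^{-2(d-1)}
\end{equation}
whenever $B$ contains the cubes of radius $r$ around $u$ and
$u+2r\mathbf e_i$. We chain such bounds by means of the inequality
$\la s_us_{v}\ra_B\ge\la s_us_{z}\ra_B\la s_{z}s_v\ra_B$. A step between
neighbors costs at most a factor $x$, so we may assume that $n$ is large.

Define the \emph{margin} of a vertex as its distance from the nearest face of
$B$. Starting from any vertex, at most $d$ unit steps lead to margin at least
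$1$. Suppose that the margin is at least $\delta$, where $\delta\le n/8$. For
each coordinate which is at distance less than $2\delta$ from a face, move by
$2\delta$ away from that face. Each of these at most $d$ steps satisfies the
hypothesis of \eqref{hop} with $r=\delta$, and afterwards the margin is at
least $2\delta$. Repeating this for $\delta=1,2,4,\dots$, we reach margin at
least $n/8$ in $O(\log n)$ steps.

Finally, two vertices of margin at least $n/8$ can be joined by boundedly many
steps as in \eqref{hop} and at most $d$ unit steps. Any $u,v\in B$ are thus
joined by $O(\log n)$ steps, each of which costs at most a factor $n^{-C}$.
\qed

\end{document}
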